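\documentclass[12pt,oneside,a4paper]{article}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\vep}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{thm}{Theorem}[section]
\newtheorem{assump}[thm]{Assumption}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{proof}{\begin{trivlist}\item[]{\em Proof:}\/}{\hfill$\Box$\end{trivlist}}

\begin{document}
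\title{Ergodicity and energy transport in generic anharmonic crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an infinite unpinned crystal in $d\ge1$ dimensions which obeys Newton's equations, with no noise and no small parameter. Neighboring cells are joined by convex springs, and each cell has many internal degrees of freedom with a common potential $\Phi$. We prove that for a generic $\Phi$, in the sense of Baire in the $C^1$ topology, the dynamics is uniquely defined, the Gibbs state is ergodic, and energy and momentum are the only extensive conserved quantities besides the strain.

Consequently the thermal Drude weight vanishes. For all initial states of small relative entropy density, the energy profile does not move on the Euler scale, to first order in the amplitude. In one dimension, the remaining hydrodynamic fields travel at the adiabatic speed of sound. Potentials with these properties lie arbitrarily close to the harmonic one.
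\end{abstract}

\section{Introduction.}

Harris, Lukkarinen, Teufel and Theil \cite{HLTT}, extending work of Mielke \cite{Mi}, determined how energy moves through a harmonic lattice with an acoustic dispersion relation. On the Euler scale, where distances and times are of order $\vep^{-1}$, it splits into a macroscopic wave, an H-measure and a Wigner measure. All three parts travel ballistically, because each normal mode conserves its own energy.

A real crystal is expected to behave differently. Sound should survive on the Euler scale, whereas heat should stay where it is. This expectation rests on an ergodic hypothesis: anharmonic forces should destroy all conservation laws except those of strain, momentum and energy \cite{Sp}. The hypothesis is also a first step towards Fourier's law \cite{BLR}, since a further conserved quantity which overlaps with the energy current makes the Green--Kubo conductivity infinite. We are not aware of a published proof for any translation invariant anharmonic crystal with fixed deterministic forces.

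Here we prove the hypothesis, at the level of conserved quantities with finite susceptibility, for a dense $G_\delta$ set of potentials of the unit cell (Theorem~\ref{th:main}). For the same potentials the infinite dynamics is ergodic. It follows (Corollary~\ref{th:cor}) that a small macroscopic perturbation of equilibrium has an energy profile $\En$ and, in $d=1$, a momentum profile $P$ which satisfy
\begin{equation}
\partial_t\En=0,\qquad \partial_t^2P=c_s^2\,\partial_X^2P ,
\end{equation}
where $c_s$ is the adiabatic sound speed. The amplitude of the perturbation may vanish arbitrarily slowly as $\vep\to0$, and local equilibrium is not assumed.

Earlier work on this problem takes one of three routes.
\begin{itemize}
\item With a conservative noise added to the dynamics, the stationary states can be classified \cite{FFL,LO} and the Euler equations derived \cite{OVY,BEO}. These results cover large amplitudes, which ours do not.
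\item For weak nonlinearity one can study times up to the kinetic scale \cite{LS,DH,VW}; see \cite{GLM} for a review. Such results do not reach the infinite time limit at fixed coupling.
\item Linear systems can be solved. Harmonic crystals are ergodic \cite{LL} but have infinitely many extensive conserved quantities. In the harmonic chain with random masses, localization freezes the temperature profile \cite{BHO}.
\end{itemize}
For general one-dimensional systems, Doyon \cite{Do} derived linearized Euler equations on the space of all conserved charges. Determining that space is the problem solved here for our crystals.

Category arguments for ergodicity go back to Oxtoby and Ulam \cite{OU}, and were used for polygonal billiards in \cite{KMS}. In finite dimensions, generic smooth Hamiltonians are not ergodic \cite{MM}. Our argument adds to the cell potential a $C^1$-small perturbation made of tiny bumps with random signs. For a long time no bump is visited twice, so the signs behave like fresh coin tosses, both forward and backward in time. This forces every conserved quantity to be nearly invariant under rotations of the internal velocities. For a generic potential the invariance is exact, and commutators then identify the conserved quantities.

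Several ingredients are borrowed. Treating a random potential as fresh until the path meets itself is the idea of Kesten and Papanicolaou \cite{KP}. Forward and backward martingales are used as in \cite{LZ}, and the commutator argument is modeled on \cite{FFL}. The space $\cC$ below is Varadhan's \cite{Va}, and generic uniqueness of solutions is due to Orlicz \cite{Or}.

Section~\ref{sec:model} defines the model and Section~\ref{sec:main} states the results. The proofs are in Sections~\ref{sec:proof} and~\ref{sec:cor}, with two estimates deferred to the Appendix.

\subsection{Relation with solid state physics}

Suppose that each cell contains $n+1$ atoms of unit mass with scalar displacements. The forces inside a cell are invariant under a common shift, and one atom of each cell is tied by springs to its copies in the neighboring cells. Choose orthonormal coordinates in which $u\in\R$ describes the center of mass and $y\in\R^n$ the internal motion. The displacement of the bonded atom is then a multiple of $\phi=u+b\cdot y$, with a fixed $b\ne0$. For quadratic potentials this is a harmonic crystal with one acoustic branch and $n$ optical branches.

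Our results have the following limits. The number $n$ must be large and the temperature is fixed. Generic $C^1$ potentials are not $C^2$, and the theorem decides nothing about a particular one, such as a quartic. We exclude ballistic heat transport but do not prove Fourier's law. For $d\ge2$ we obtain the wave equation for sound only when the springs between cells are harmonic.

\section{The microscopic model}\label{sec:model}

The state of the cell $x\in\Z^d$ is $z_x=(r_x,y_x,P_x,v_x)$. Here $r_{i,x}=\phi_{x+e_i}-\phi_x$, $i=1,\dots,d$, are the strains, $P_x=\dot u_x$, and $v_x=\dot y_x$. We call $(r,y)$ positions and $(P,v)$ momenta. The energy of the cell is
\begin{equation}
\En_x=\tfrac12P_x^2+\tfrac12|v_x|^2+\Phi(y_x)+\sum_iV(r_{i,x}),\qquad \Phi(y)=\tfrac12|y|^2+W(y).
\end{equation}
With $s_x=P_x+b\cdot v_x$ and $f_x=\sum_i(V'(r_{i,x})-V'(r_{i,x-e_i}))$, Newton's equations read
\begin{equation}\label{eq:newton}
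\dot r_{i,x}=s_{x+e_i}-s_x,\quad \dot y_x=v_x,\quad \dot P_x=f_x,\quad \dot v_x=bf_x-\nabla\Phi(y_x).
\end{equation}
We solve them in the Hilbert space $\cZ=\{z:\sum_xe^{-|x|}|z_x|^2<\infty\}$.

\begin{assump}\label{th:ass}
Let $d\ge1$, $n\ge1000\,d^2$ and $b\in\R^n\setminus\{0\}$. Let $V''\in C_b^\infty(\R)$ with $\inf V''>0$, and let $V$ be even if $d\ge2$. The function $W$ belongs to the Banach space $\cX$, the closure of $C_b^\infty(\R^n)$ in the norm $\|W\|=\sup|W|+\sup|\nabla W|$.
\end{assump}

Let $\mu_W$ be the Gibbs state at temperature one, with expectation $\E$. The momenta are independent standard Gaussians, and the $y_x$ are independent with density proportional to $e^{-\Phi}$. The strain field is independent of both. For $d=1$ the $r_x$ are independent with density proportional to $e^{-V}$. For $d\ge2$ their law is the gradient Gibbs measure of zero tilt, which is the limit of the periodic Gibbs measures \cite{FS}. In both cases $\E V'(r_{i,x})=0$.

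We use the following known facts. The measure $\mu_W$ is ergodic under the translations $\tau_x$ and has a trivial tail \cite{FS,Sh}. By uniform convexity the strains have Gaussian tails, and functions of the strains satisfy the Brascamp--Lieb inequality $\Var F\le C\,\E|\nabla_rF|^2$ \cite{BL}. Finally, the marginals of $\mu_W$ on finite sets satisfy Talagrand's inequality with a uniform constant \cite{OV}: any law $\nu$ can be coupled to such a marginal with mean square distance at most $C$ times its relative entropy. For the $y_x$ this holds because their law is a bounded perturbation of a Gaussian.

\subsection{Energy current and conserved charges}

A function is {\em local\/} if it depends on finitely many $z_x$. Let $\cD$ be the local $C^1$ functions which are bounded together with their derivatives. Write $D_x=\partial/\partial\phi_x$, taken at fixed $y$. The generator of (\ref{eq:newton}) is
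\begin{equation}
\Lv=\sum_x\Bigl(s_xD_x+v_x\cdot\nabla_{y_x}+f_x\partial_{P_x}+(bf_x-\nabla\Phi(y_x))\cdot\nabla_{v_x}\Bigr).
\end{equation}
Energy is conserved locally:
\begin{equation}\label{eq:current}
\Lv\En_x=\sum_i(j_{i,x-e_i}-j_{i,x}),\qquad j_{i,x}=-V'(r_{i,x})\,s_{x+e_i}.
\end{equation}
When the site index is omitted, we mean $x=0$.

For finite $\Lambda$, let $\E_\Lambda$ be the conditional expectation which resamples $(\phi_x,y_x,P_x,v_x)_{x\in\Lambda}$ and keeps the exterior fixed. Let $\cC$ consist of the local $F\in L^2(\mu_W)$ with $\E_\Lambda F=0$ for some $\Lambda$. It contains $\Lv\cD$ and all square integrable local functions that are odd in the momenta. For $F\in\cC$ the sums
\begin{equation}
\|F\|_\cH^2=\sum_x\E[F\,\tau_xF],\qquad \ell_\En(F)=\sum_x\E[\En_xF],\qquad \ell_P(F)=\sum_x\E[P_xF]
\end{equation}
have finitely many non-zero terms. The first is the variance per site of $\sum_x\tau_xF$.

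\begin{defn}
A {\em conserved charge\/} is a linear functional $\ell$ on $\cC$ such that $|\ell(F)|\le C\|F\|_\cH$ for all $F\in\cC$ and $\ell(\Lv g)=0$ for all $g\in\cD$.
\end{defn}

Any extensive conserved quantity with finite variance per site defines a charge through its covariance with $F$. No locality or smoothness is required of it. Energy and momentum give $\ell_\En$ and $\ell_P$. The total strain is determined by the exterior variables, so it gives the zero functional.

\section{Main results}\label{sec:main}

\begin{thm}\label{th:main}
Under Assumption~\ref{th:ass} there is a dense $G_\delta$ set $\cG\subset\cX$ such that the following holds for every $W\in\cG$.
\begin{enumerate}
\item For each initial state in $\cZ$, (\ref{eq:newton}) has a unique solution in $C(\R,\cZ)$. The resulting flow is continuous and preserves $\mu_W$.
\item The flow is ergodic with respect to $\mu_W$.
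\item Every conserved charge is a linear combination of $\ell_\En$ and $\ell_P$.
\end{enumerate}
\end{thm}

To describe transport, consider any initial laws $\nu_\vep$ whose relative entropy satisfies
\begin{equation}\label{eq:entropy}
H(\nu_\vep|\mu_W)\le\alpha_\vep^2\vep^{-d},\qquad \vep^{d/2}\le\alpha_\vep\to0 .
\end{equation}
This allows perturbations of amplitude $\alpha_\vep$ over a region of diameter $\vep^{-1}$. It also allows equilibrium fluctuations, for which $\nu_\vep=\mu_W$ and $\alpha_\vep=\vep^{d/2}$. For local $F$ and $\chi\in C_c^\infty(\R^d)$ let
\begin{equation}
\Xi_t(F,\chi)=\frac{\vep^d}{\alpha_\vep}\sum_x\chi(\vep x)\bigl(\tau_xF(z(t/\vep))-\E F\bigr).
\end{equation}
For $d=1$ we also define, in terms of single site covariances,
\begin{equation}
c_s^{-2}=\Var r-\frac{\Cov(r,\En)^2}{\Var\En},\qquad \sigma=c_s^2\Bigl(r-\frac{\Cov(r,\En)}{\Var\En}\,\En\Bigr).
\end{equation}

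\begin{cor}\label{th:cor}
Let $W\in\cG$. The thermal Drude weight vanishes: along cubes $\Lambda$,
\begin{equation}\label{eq:drude}
\lim_{T\to\infty}\limsup_{\Lambda\uparrow\Z^d}\frac1{|\Lambda|}\,\E\Bigl|\frac1T\int_0^T\sum_{x\in\Lambda}j_{i,x}(t)\,\dd t\Bigr|^2=0 .
\end{equation}
Under (\ref{eq:entropy}), the following limits hold in $L^1(\nu_\vep)$ as $\vep\to0$, for all $t$ and $\chi$.
\begin{enumerate}
\item $\Xi_t(\En,\chi)-\Xi_0(\En,\chi)\to0$.
\item If $d=1$, then $\Xi_t(\sigma\pm c_sP,\chi)-\Xi_0(\sigma\pm c_sP,\chi(\cdot\mp c_st))\to0$.
\item If $V(r)=r^2/2$, in any dimension, the fields $\Xi_t(r_i,\cdot)$ and $\Xi_t(P,\cdot)$ satisfy the time-integrated weak form of $\partial_tr=\nabla P$, $\partial_tP=\operatorname{div}r$, with an error tending to zero.
\end{enumerate}
\end{cor}

The speed $c_s$ exceeds the isothermal value $(\Var r)^{-1/2}$ whenever $\Cov(r,\En)\neq0$, that is, when the chain has thermal expansion. For harmonic $V$ and $W=0$, heat moves ballistically as in \cite{HLTT,Mi}. The corollary shows that arbitrarily small changes of the forces put an end to this.

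\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

For a cube $\Lambda$, the {\em flow in $\Lambda$\/} is the Hamiltonian flow of the cells in $\Lambda$ with all exterior variables frozen. For smooth $W$ it preserves the conditional Gibbs measures in $\Lambda$.

If $W_0\in C_b^\infty$, the vector field (\ref{eq:newton}) is Lipschitz on $\cZ$, with some constant $C_{W_0}$. Its flow is the limit of the flows in cubes, so it preserves $\mu_{W_0}$. By Gronwall's inequality, any solution for another potential $W$ stays within $C\|W-W_0\|\,|t|e^{C_{W_0}|t|}$ of the $W_0$-solution with the same data.

Let $\mathcal U_k$ be the union over $W_0\in C_b^\infty$ of the open balls with center $W_0$ and radius $k^{-2}e^{-kC_{W_0}}$. It is open and dense. If $W\in\bigcap_k\mathcal U_k$, the corresponding centers $W_k$ have flows which form a Cauchy sequence, uniformly on $\cZ$ and on bounded time intervals. To compare two of them, use the Lipschitz constant of the one with the larger radius. The limit solves (\ref{eq:newton}), and by the same estimate it is the only solution. Since $\mu_{W_k}\to\mu_W$ weakly on $\cZ$, item 1 holds for such $W$.

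For $p\ne q$ let
\[
R=v_0^q\,\partial_{v_0^p}-v_0^p\,\partial_{v_0^q}
\]
be a rotation of the internal velocity at the origin. If $G$ is a local $C_c^\infty$ function, then $RG\in\cC$ for every $W$. The main step is the following.

\begin{prop}\label{th:dense}
For each such $R$ and $G$ and each $\eta>0$, there is an open dense set of $W\in\cX$ for which some $g\in\cD$ satisfies
\begin{equation}\label{eq:goal}
\|RG-\Lv g\|_{L^2(\mu_W)}+\|RG-\Lv g\|_\cH<\eta .
\end{equation}
\end{prop}

For fixed $g$, the left side of (\ref{eq:goal}) is continuous in $W$, so the set is open. Density is proved in the next three subsections. We define $\cG$ as the intersection of the $\mathcal U_k$ and of these sets, for all $R$, all $\eta=1/k$, and countably many $G$ which are $C^1$-dense among the $C_c^\infty$ functions of the variables in each cube.

\subsection*{A random potential and its refreshed dynamics}

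Fix $W_0\in C_b^\infty$ and $\delta>0$. Let $B$ be the open unit ball of $\R^n$, and let $w\ge0$ be a non-zero smooth radial function vanishing outside $B$. A small $\kappa=\kappa(n,w)>0$ will be fixed in Lemma~\ref{th:fresh}. For signs $\xi=(\xi_c)_{c\in\kappa\Z^n}$ and $0<h\le1$, put
\begin{equation}
W_\xi(y)=\delta h\sum_c\xi_c\,w(y/h-c).
\end{equation}
Then $W_\xi\in C_b^\infty$ and $\|W_\xi\|\le C(n,w)\,\delta$. It therefore suffices to prove (\ref{eq:goal}) for $W=W_0+W_\xi$, with some $h$ and $\xi$. From now on constants may depend on everything except $h$ and $\xi$, and limits refer to $h\to0$.

Let $T=h^{-2}$, and let $\Lambda$ be the centered cube with side about $h^{-4d-5}$, so that $|\Lambda|\le Ch^{-9d^2}$. Write $Y_x=y_x/h$. A {\em visit\/} of the cell $x$ to the ball $c$ is a maximal time interval on which $Y_x-c\in B$.

The {\em refreshed dynamics\/} is the flow in $\Lambda$ in which every visit uses a new independent sign. More precisely, each pair $(x,c)$ carries a two-sided sequence of signs. Its zeroth term $\xi_{x,c}$ enters the potential $W_0+W_{\xi_x}$ of the cell $x$, and the sequence is shifted at the end of each visit. Let $\PP$ be the uniform law of the signs, and set
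\[
Z_\xi=\int e^{-W_\xi(y_0)}\,\dd\mu_{W_0},\qquad \bar Z=\int Z_\xi\,\dd\PP .
\]
Between the ends of visits the motion is Hamiltonian. The shifts preserve $\PP$ and do not change the energy, because $w$ vanishes on $\partial B$. Hence the probability measure
\begin{equation}\label{eq:stat}
\bar Z^{-|\Lambda|}\prod_{x\in\Lambda}e^{-W_{\xi_x}(y_x)}\;\dd\mu_{W_0}\,\dd\PP
\end{equation}
is invariant, and we start the process from it.

The flux through the spheres is finite: each cell makes on average at most $C/h$ entries per unit time. As for billiards \cite[Ch.~6]{CFS}, it follows that almost every trajectory has finitely many crossings in finite time, all transversal and at distinct times. The sign used at an entry is uniform and independent of the past. In the same way, the sign discarded at an exit is uniform and independent of the future.

A {\em coincidence\/} occurs if two different visits during $[0,T]$, by the same cell or by different cells, use the same ball. By Lemma~\ref{th:fresh} and the assumption on $n$,
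\begin{equation}\label{eq:coinc}
\operatorname{Prob}(\text{coincidence})=o(|\Lambda|^{-1}).
\end{equation}

\subsection*{Time averages in the refreshed dynamics}

Let $\Lambda'$ be the centered cube with half the side of $\Lambda$. Let $a$ be either $1_{\{0\}}$ or $|\Lambda'|^{-1/2}1_{\Lambda'}$. For a function $F$ of the cells and signs within a fixed distance of the origin, possibly depending on $h$, put
\[
A_a(F)=\frac1T\int_0^T\sum_xa_x\,\tau_xF\,\dd t .
\]
We call $F$ {\em negligible\/} if $\Var A_a(F)\to0$ for both choices of $a$. Our aim is to show that $RG$ is negligible.

Under (\ref{eq:stat}), the remaining data of the cells are independent of each other and of $r$. Conditioning on $r$, and using the Brascamp--Lieb inequality and stationarity, we get
\begin{equation}\label{eq:static}
\Var A_a(F)\le\Var\sum_xa_x\tau_xF\le C\bigl(\|F\|_2^2+\|\nabla_rF\|_2^2\bigr).
\end{equation}
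We may thus discard errors that are small in the norm on the right.

{\em Step 1: derivatives of sign sums.} Consider the sums
\begin{align}
[\psi]&=\sum_c\xi_{0,c}\,1_B(Y_0-c)\,\psi(Y_0-c,z),\label{eq:one}\\
[\psi]&=\sum_{c,c'}\xi_{0,c}\,\xi_{x',c'}\,1_B(Y_0-c)\,1_B(Y_{x'}-c')\,\psi(Y_0-c,Y_{x'}-c',z).\label{eq:two}
\end{align}
In (\ref{eq:two}) the site $x'$ is fixed, and $c'\ne c$ if $x'=0$. Let $\psi$ be smooth on the closed balls, and local and compactly supported in $z$. Denote by $[\psi]^{\displaystyle\cdot}$ the time derivative between jumps.

The quantity $TA_a([\psi]^{\displaystyle\cdot})$ equals the increment of $\sum a_x\tau_x[\psi]$ over $[0,T]$, minus its jumps. The increment has bounded variance by (\ref{eq:static}). The jump at an entry of the cell $x$ is the new sign times a quantity determined by the past, of size at most $C\sum_{|x''-x|\le C}|a_{x''}|$. The entry jumps therefore add up to a martingale with variance at most $CT/h$. The exit jumps add up to a martingale in reversed time, with the same bound. Hence
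\[
\Var A_a([\psi]^{\displaystyle\cdot})\le CT^{-2}+C(Th)^{-1}\to0,
\]
and $[\psi]^{\displaystyle\cdot}$ is negligible.

{\em Step 2: sign sums.} We claim that $[\theta]$ is negligible for every smooth $\theta$ which is local in $z$ and polynomially bounded, together with its derivatives. By (\ref{eq:static}) we may insert cutoffs. So assume that $\theta$ has compact support, inside the open balls and away from $v_0=0$. In the case (\ref{eq:two}) let
\[
\psi(Y,Y',z)=-\int_0^\infty\theta(Y+\tau v_0,Y'+\tau v_{x'},z)\,\dd\tau,
\]
and omit $Y'$ in the case (\ref{eq:one}). Since $\dot Y_x=v_x/h$ and the random force is bounded, we have $h[\psi]^{\displaystyle\cdot}=[\theta]+O(h)$ in the norm of (\ref{eq:static}). Step 1 gives the claim.

{\em Step 3: fast oscillations.} Let $m$ be smooth and $\kappa\Z^n$-periodic with mean zero, and let $G'$ be a local $C_c^\infty$ function. Then $m(Y_0)G'(z)$ is negligible. Indeed, by (\ref{eq:static}) we may take $m=e^{\mathrm ik\cdot Y}$ with $k\neq0$, and assume that $G'$ vanishes near $k\cdot v_0=0$. Up to $O(h)$, the product is then the time derivative of $h\,m(Y_0)G'/(\mathrm ik\cdot v_0)$, which has no jumps.

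{\em Step 4: the rotation.} Apply Step 1 to (\ref{eq:one}) with
\[
\psi(Y,z)=(Y^pv_0^q-Y^qv_0^p)\,G(z).
\]
Since $v_0\cdot\nabla_Y\psi=0$, the derivative has no term of order $1/h$. Let $\Lv_0$ be the generator for $W_0$, acting at fixed $Y$. Then
\[
[\psi]^{\displaystyle\cdot}=[\Lv_0\psi]-\delta\sum_{c,x',c'}\xi_{0,c}\,\xi_{x',c'}1_B(Y_0-c)\,\nabla w(Y_{x'}-c')\cdot\nabla_{v_{x'}}\psi(Y_0-c,z).
\]
By Step 2, the first term and all terms with $(x',c')\ne(0,c)$ are negligible. The remaining terms contain no signs, because $\xi_{0,c}^2=1$. Their sum is a finite sum of periodic functions of $Y_0$ times local $C_c^\infty$ functions. By Step 3 we may replace it by its mean over $Y_0$. Using that $w$ is radial and that $\int Y^p\partial_kw=-\delta_{pk}\int w$, we find that this mean is
\[
-\delta\kappa^{-n}\int\nabla w(Y)\cdot\nabla_{v_0}\psi(Y,z)\,\dd Y=\delta\kappa^{-n}\Bigl(\int w\Bigr)RG .
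\]
Thus $RG$ is negligible.

\subsection*{Return to a deterministic potential}

Now let all cells use a single family $\xi$, fixed in time, and let $z$ evolve by the flow in $\Lambda$ for $W=W_0+W_\xi$. Give the pairs $(\xi,z)$ the weight
\[
\dd M=\bar Z^{-|\Lambda|}\prod_{x\in\Lambda}e^{-W_\xi(y_x)}\,\dd\mu_{W_0}\,\dd\PP .
\]
For the variables involved in this flow, $M$ is the mixture of the Gibbs measures $\mu_{W_0+W_\xi}$ with weights $(Z_\xi/\bar Z)^{|\Lambda|}\dd\PP$. Its mass is at least one by Jensen's inequality.

Flipping $\xi_c$ changes $Z_\xi$ by at most $C\mu_{W_0}(Y_0-c\in B)$. The squares of these numbers add up to at most $Ch^n$. The bounded differences inequality therefore shows that the mass of $M$ is at most $\exp(C|\Lambda|^2h^n)=1+o(|\Lambda|^{-1})$.

A trajectory without coincidence is specified by its initial state and by the signs of its visits. These signs belong to different balls, so $M$ and the refreshed dynamics give such trajectories the same weight. By (\ref{eq:coinc}), all other trajectories have total $M$-mass $o(|\Lambda|^{-1})$.

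Let $m_a$ be the mean of $A_a(RG)$ in the refreshed dynamics. Since $|A_a(RG)|\le C|\Lambda|^{1/2}$, we obtain
\[
\sum_a\int(A_a(RG)-m_a)^2\,\dd M\to0,
\]
where the sum is over the two choices of $a$. Hence there are signs $\xi=\xi(h)$ such that, for the deterministic potential $W=W_0+W_\xi$,
\begin{equation}\label{eq:det}
\Var_{\mu_W}A_a(RG)\to0\quad\text{for both choices of }a .
\end{equation}

It remains to construct $g$. Let $F_t$ be $RG$ composed with the flow in the smaller centered cube of side $\varrho\approx h^{-4}$. Put
\[
\bar F=\frac1T\int_0^TF_t\,\dd t,\qquad g=-\int_0^T\Bigl(1-\frac tT\Bigr)F_t\,\dd t .
\]
Then $g\in\cD$. Moreover $\bar F\in\cC$, because this flow preserves the conditional Gibbs measures.

The vector field has finite range and derivatives bounded by $C/h$. Gronwall's inequality with exponential weights gives $|\nabla_{z_x}F_t|\le Ce^{Ct/h-|x|}$. As $T/h\ll\varrho$, the boundary of the small cube has an effect of at most $e^{-c\varrho}$ in $L^2(\mu_W)$. This has two consequences. First,
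\[
RG-\Lv g=\bar F+O(e^{-c\varrho}).
\]
The error lies in $\cC$ and has range $O(\varrho)$, so it is small in both norms. Second, $\sum_xa_x\tau_x\bar F=A_a(RG)+o(1)$ in $L^2(\mu_W)$.

With $a=1_{\{0\}}$, (\ref{eq:det}) gives $\|\bar F\|_2\to0$. For the other choice of $a$, note that $\bar F$ is bounded and that its covariances have range $O(\varrho)$. Thus
\[
\Var\sum_xa_x\tau_x\bar F=\|\bar F\|_\cH^2+O(\varrho^{d+1}h^{4d+5})=\|\bar F\|_\cH^2+O(h),
\]
and $\|\bar F\|_\cH\to0$ as well. This proves Proposition~\ref{th:dense}.

\subsection*{Classification of the charges}

Let $W\in\cG$. Let $\ell$ be a linear functional on $\cC$ which vanishes on $\Lv\cD$ and is bounded either in the $L^2$ norm or in the $\cH$ norm. We show that $\ell=0$ in the first case, and that $\ell=\beta\ell_\En+\gamma\ell_P$ in the second.

Consider the functions with $\E_\Lambda F=0$ which depend only on $(y_x,P_x,v_x)_{x\in\Lambda}$ and on the bonds touching $\Lambda$. On this subspace $\ell$ is $L^2$-bounded, so $\ell(F)=\E[Q_\Lambda F]$ for some $Q_\Lambda$ in the subspace. For fixed exterior, $Q_\Lambda$ is a locally integrable function of finitely many real variables, and we differentiate it as a distribution. We write $Q$ in statements valid for every $\Lambda$ containing the sites involved. A star denotes the formal adjoint in $L^2(\mu_W)$. Identities for compactly supported test functions extend by cutoffs to polynomially bounded ones.

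{\em Step 1: rotations.} By the definition of $\cG$, the functional $\ell$ vanishes on all $RG$ and their translates. So $Q$ depends on $v_x$ only through $K_x=|v_x|^2/2$. In particular, $\ell(F)$ does not change if we average $F$ over the directions of the $v_x$.

{\em Step 2: exchange of energy.} Put $X_x^p=\partial_{y_x^p}+b^pD_x$ and $F_x^p=b^pf_x-\partial_p\Phi(y_x)$, and let $S_x^p=X_x^p+F_x^p\partial_{K_x}$. Let $G$ be a test function of $(r,y,P,K)$. The average of $\Lv(v_x^pG)$ over directions is
\[
F_x^pG+\frac{2K_x}n\,S_x^pG=-(S_x^p)^*\Bigl(\frac{2K_x}nG\Bigr).
\]
Here we used that $K_x$ has density proportional to $K^{n/2-1}e^{-K}$ and that $S^p_x$ annihilates the total energy. Hence $S_x^pQ=0$.

Replace each $K_x$ by $I_x=K_x+\Phi(y_x)$. This is a $C^1$ change of variables with Jacobian one, after which
\[
S_x^p=\partial_{y_x^p}+b^p(D_x+f_x\partial_{I_x})
\]
has smooth coefficients. For neighbors $x,x'$, with $r_{xx'}$ the strain of their bond,
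\[
[S_x^p,S_{x'}^p]=(b^p)^2\,V''(r_{xx'})\,(\partial_{I_{x'}}-\partial_{I_x}).
\]
Choosing $p$ with $b^p\ne0$, we see that $\partial_{K_x}Q$ does not depend on $x$.

Equivalently, $\lambda(G)=\ell(\partial_{K_x}^*G)$ is independent of $x$. Here $\partial_{K_x}^*=-\partial_{K_x}+k_x$, where $k_x=1-(n/2-1)/K_x$ is centered. Since $n>4$, we have $k_x\in L^2$, and cutoffs near $K_x=0$ can be removed. Average over a cube $\Gamma$ which avoids the sites of $G$:
\[
\lambda(G)=\ell(G_\Gamma),\qquad G_\Gamma=|\Gamma|^{-1}\sum_{x\in\Gamma}k_xG .
\]
The terms are orthogonal in $L^2$, so $\|G_\Gamma\|_2\to0$ as $\Gamma$ grows. In the $\cH$ norm, a covariance vanishes unless each factor $k_x$ shares its site with the other $k$ or with the other copy of $G$. The second possibility arises for $O(|\Gamma|)$ pairs only. By translation ergodicity,
\[
\|G_\Gamma\|_\cH^2=\E[k_0^2]\,\Bigl\||\Gamma|^{-1}\sum_{x\in\Gamma}\tau_xG\Bigr\|_2^2+O(|\Gamma|^{-1})\to\E[k_0^2]\,(\E G)^2 .
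\]
Thus $\lambda(G)=\beta\,\E G$ for a constant $\beta$, and $\beta=0$ in the $L^2$ case. After subtracting $\beta\ell_\En$, we may assume that $Q$ does not depend on $v$. Then $X_x^pQ=0$.

{\em Step 3: exchange of momentum.} Let $\Lv'=\sum_x(P_xD_x+f_x\partial_{P_x})$. If $G$ does not depend on $v$, then $\Lv G-\Lv'G$ is linear in $v$, so $\ell(\Lv'G)=0$. As $\Lv'$ does not differentiate in $y$, this extends by approximation to $(X_x^p)^*G$, which contains the merely continuous factor $\nabla\Phi$. Also $\ell((X_x^p)^*G)=0$. Therefore $\ell$ vanishes on
\[
[\Lv',(X_x^p)^*]\,G=-b^p\sum_{x'\sim x}V''(r_{xx'})\,(\partial_{P_{x'}}^*-\partial_{P_x}^*)\,G .
\]
Take $G=H(P)G_0(r,y)$, where $H$ is a fixed product of Hermite polynomials. Then $\partial_{P_x}^*H$ is again such a product, with the degree at $x$ raised by one. By orthogonality there are $q_x\in L^2$, depending only on $(r,y)$, such that $\ell(G_0\,\partial_{P_x}^*H)=\E[q_xG_0]$. They satisfy
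\begin{equation}\label{eq:ell}
\sum_{x'\sim x}V''(r_{xx'})(q_{x'}-q_x)=0 .
\end{equation}

In the $L^2$ case we have $\sum_x\|q_x\|_2^2<\infty$, by orthogonality. The same holds in the $\cH$ case if $H\ne1$. Indeed, for each $x$, only boundedly many translates of the products $\partial_{P_{x'}}^*H$ coincide with $\partial_{P_x}^*H$, and therefore $\|\sum_xG_x\partial_{P_x}^*H\|_\cH^2\le C_H\sum_x\|G_x\|_2^2$. Multiplying (\ref{eq:ell}) by $q_x$ and summing over $x$ gives $q=0$.

In the $\cH$ case with $H=1$, the field $q_x$ is stationary. Multiplying (\ref{eq:ell}) by $q_x$ and taking the expectation gives $q_x=q_{x'}$ for neighbors. By ergodicity $q_x$ is a constant $\gamma$. After subtracting $\gamma\ell_P$, we may assume that $Q$ does not depend on $P$.

{\em Step 4: positions.} The average of $\Lv'(P_xG_0)$ over $P$ is $f_xG_0+D_xG_0=-D_x^*G_0$. Thus $D_xQ=0$, and then $X_x^pQ=0$ gives $\nabla_{y_x}Q=0$. Hence $Q_\Lambda$ depends only on the exterior. Since $\E_\Lambda Q_\Lambda=0$, it vanishes.

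The $\cH$ case is item 3 of the theorem. For item 2, let $F\in L^2(\mu_W)$ be invariant under the flow. Then $\E[F\,\Lv g]=0$ for all $g\in\cD$, so $F$ is orthogonal to $\cC$. This means that $F=\E_\Lambda F$ for every $\Lambda$, and $F$ is constant by tail triviality. \hfill$\Box$

\section{Proof of Corollary \ref{th:cor}}\label{sec:cor}

By Theorem~\ref{th:main} and the Hahn--Banach theorem, any $F\in\cC$ with $\ell_\En(F)=\ell_P(F)=0$ is a limit in $\cH$ of functions $\Lv g$, $g\in\cD$. This applies to $j_i$, by parity and because $\E V'(r)=0$. So for every $\eta>0$,
\begin{equation}\label{eq:decomp}
j_i=\Lv g+F,\qquad\|F\|_\cH<\eta .
\end{equation}
Replacing $g$ by its part even in the momenta, we may take $F$ odd. The contribution of $\Lv g$ to (\ref{eq:drude}) is a boundary term in time, of order $T^{-2}$ by the variance bound in (\ref{eq:static}). By stationarity, that of $F$ is at most $\eta^2$. This proves (\ref{eq:drude}).

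The flow preserves relative entropy, so Lemma~\ref{th:entr} applies at all times. Let $\partial_i^\vep$ denote a difference quotient with step $\vep$. By (\ref{eq:current}),
\[
\Xi_t(\En,\chi)-\Xi_0(\En,\chi)=\sum_i\int_0^t\Xi_{t'}(j_i,\partial_i^\vep\chi)\,\dd t' .
\]
Insert (\ref{eq:decomp}). The term with $\Lv g$ equals $\vep(\Xi_t-\Xi_0)(g,\partial_i^\vep\chi)$, which tends to zero by part (i) of the lemma. By part (ii), the term with $F$ is at most $C\eta$ in the limit. This proves item 1.

The same argument removes the time integral of $\Xi(b\cdot v,\chi)$, since $b\cdot v=\Lv(b\cdot y)$ and $b\cdot y$ is Lipschitz. Together with (\ref{eq:newton}), this proves item 3.

Let now $d=1$. Then $\mu_W$ is a product measure, and $\|\cdot\|_\cH$ extends to all centered local functions. Integration by parts gives $\Cov(V'(r),r)=1$ and $\Cov(V'(r),\En)=0$. Hence $U=V'(r)-\sigma+\E\sigma$ is centered and uncorrelated with $r$, $\En$ and $P$.

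We check that $U$ is a limit of elements of $\cC$. It is the sum of a centered function of $(y,P,v)$, which lies in $\cC$, and a centered function $U_0(r_0)$ uncorrelated with $r_0$. Solve $U_0=\partial_r^*G=V'G-G'$ with $G\in L^2$. Then $\E G=\Cov(r_0,U_0)=0$. For $x\ge1$,
\[
U_0(r_0)-V'(r_x)G(r_0)=(\partial_{r_0}^*-\partial_{r_x}^*)\,G(r_0)\in\cC .
\]
The average of $V'(r_x)G(r_0)$ over $1\le x\le N$ has $\cH$ norm $O(N^{-1/2})$, which proves the claim.

Consequently $U$ has a decomposition like (\ref{eq:decomp}), and we may replace $V'(r)$ by $\sigma$ in the momentum balance. By item 1 and (\ref{eq:newton}), the fields then satisfy
\[
\partial_t\sigma=c_s^2\,\partial_XP,\qquad\partial_tP=\partial_X\sigma
\]
weakly, up to vanishing errors. The replacements remain valid for test functions which depend smoothly on time, as the additional terms are $O(\vep)$. Testing $\sigma\pm c_sP$ with $\chi(\cdot\mp c_s(t-t'))$, $0\le t'\le t$, gives item 2. \hfill$\Box$

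\appendix
\section{Technicalities}

The first lemma shows that the noise itself prevents returns to a ball. It requires no information about the long time behavior of the flow for $W_0$.

\begin{lemma}\label{th:fresh}
If $\kappa$ is small enough, depending only on $n$ and $w$, then for small $h$ the refreshed dynamics has a coincidence with probability at most $Ch^{n/20-18d^2-8}$.
\end{lemma}

\begin{proof}
Call a state {\em good\/} if all variables entering the flow in $\Lambda$ are bounded by $h^{-1/10}$, and if $|v_x|\ge h^{1/10}$ and $|y_x-y_{x'}|\ge h^{1/10}$ for all $x\ne x'$ in $\Lambda$. There are $O(h^{-4})$ {\em grid times\/} in $h^2\Z\cap[0,T]$. By (\ref{eq:stat}), the state is good at all of them, except with probability $Ch^{n/10-18d^2-4}$.

Let $t_1\approx h^{1/4}$ be a multiple of $h^2$. During a time $2t_1$ after a good state, all velocities and accelerations are $O(h^{-1/10})$. So each $v_x$ changes by $o(|v_x|)$, and different cells stay at distance much larger than $h$ in the variable $y$.

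In this time no cell visits a ball twice. Indeed, $y_x$ advances monotonically in the direction of its initial velocity, so all its visits to the ball $c$ lie in an interval of length $O(h^{9/10})$. On that interval the second derivative of $\frac12|y_x-hc|^2$ is $|v_x|^2+O(h^{7/10})>0$.

Any remaining coincidence gives cells $x,x'$ and grid times $t'\le t-t_1$ with $|y_x(t)-y_{x'}(t')|\le3h$. There are $O(h^{-18d^2-8})$ such choices. It is therefore enough to prove the following. Conditionally on the past up to a time at which the state is good, which we call time $0$, and for every $y_*\in\R^n$,
\begin{equation}\label{eq:anti}
\operatorname{Prob}(|y_x(t_1)-y_*|\le3h)\le Ch^{n/20}.
\end{equation}

{\em Reduction to a martingale.} We drop the index $x$. Let $\zeta=-\delta\sum_c\xi_c\nabla w(Y-c)$ be the random force on the cell. Compare with the solution which has the same initial state and no random force on any cell. As $\zeta$ is bounded, all positions differ by $O(t_1^2)$. The other forces are Lipschitz, so
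\[
y(t_1)=y^0+\int_0^{t_1}(t_1-t)\,\zeta\,\dd t+O(t_1^4),\qquad t_1^4=O(h),
\]
where $y^0$ is known at time $0$. For $Y\in\bar B$ let $k(Y,v)=\int_0^\infty\nabla w(Y+\tau v)\,\dd\tau$, and put
\[
J=-\delta h\sum_c\xi_c\,1_B(Y-c)\,k(Y-c,v).
\]
We have $v\cdot\nabla_Yk=-\nabla w$, $|k|\le C/|v|$ and $|\nabla_vk|\le C/|v|^2$. Hence $J=O(h^{9/10})$, and $\dot J=-\zeta+O(h^{7/10})$ between jumps. Since $k=0$ at exits, $J$ jumps only at entries. Integration by parts yields
\begin{equation}\label{eq:mart}
y(t_1)=y^0-\delta h\sum_{\text{entries}}(t_1-t)\,\xi\,k+O(h),
\end{equation}
where $t$ is the time of the entry and $\xi$ is its fresh sign.

{\em Covariance of the increments.} Let $\bar v=v(0)$, and let $\pi$ be the projection onto $\bar v^\perp$. Divide $[0,t_1]$ into $N=\lceil t_1|\bar v|/h\rceil$ equal blocks. In (\ref{eq:mart}), replace $t_1-t$ by its value $\omega_j$ at the start of the block. This costs $O(t_1h/|\bar v|)=o(h)$.

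During one block, $Y$ follows a unit segment parallel to $\bar v$, up to $o(1)$. At an entry,
\[
|\bar v|\,k=K(\pi(Y-c))+o(1),\qquad K(\beta)=\int_\R\nabla w(\beta+\tau\bar v/|\bar v|)\,\dd\tau\in\bar v^\perp .
\]
The centers entered during the block are the points of $\kappa\Z^n$ in the region swept out by a hemisphere moving a unit distance. This holds up to $O(\kappa^{1-n})$ points near the boundary of that region. So $\kappa^n\sum K\otimes K$ is a Riemann sum, with error $O(\kappa)$, for
\[
\int_{\bar v^\perp}K\otimes K\,\dd\beta=A\,\pi .
\]
Here $A>0$ depends only on $n$ and $w$, because $w$ is radial, non-negative and non-zero.

Let $M_j$ be the projection by $\pi$ of the contribution of block $j$ to (\ref{eq:mart}). The $M_j$ are martingale differences. If $\kappa$ is small, their conditional covariances lie between $\sigma_j^2\pi$ and $1.1\,\sigma_j^2\pi$, where $\sigma_j$ is a fixed multiple of $\omega_jh/|\bar v|$. Moreover,
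\[
|M_j|\le C\sigma_j=o(h),\qquad\sum_j\sigma_j^2\ge c\,t_1^3h/|\bar v|\ge c\,h^{37/20}.
\]

{\em Small ball estimate.} Put $m=n/3$ and
\[
\rho_j=h^2+\sum_{i>j}\sigma_i^2+\Bigl|\pi(y^0-y_*)+\sum_{i\le j}M_i\Bigr|^2 .
\]
By Taylor's formula, the conditional mean of $\rho_j^{-m}-\rho_{j-1}^{-m}$ is at most
\[
m\,\rho_{j-1}^{-m-1}\sigma_j^2\bigl[-(n-2)+2.2\,(m+1)+o(1)\bigr]<0 .
\]
So $\rho_j^{-m}$ is a supermartingale. On the event in (\ref{eq:anti}) we have $\rho_N\le Ch^2$, while $\rho_0\ge ch^{37/20}$. The probability of the event is therefore at most $Ch^{3m/20}=Ch^{n/20}$.
\end{proof}

The second lemma is static. It turns bounds in $\cH$ into bounds for states satisfying (\ref{eq:entropy}).

\begin{lemma}\label{th:entr}
Assume (\ref{eq:entropy}). Let $\chi_\vep\to\chi$ uniformly, with supports in a fixed compact set, and let $F$ be local and continuous.
\begin{enumerate}
\item[(i)] If $F$ is Lipschitz, then $\int|\Xi_0(F,\chi_\vep)|\,\dd\nu_\vep$ is bounded.
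\item[(ii)] Suppose that $F$ is odd in the momenta and $|F|\le C(1+|(r,y)|)(1+|(P,v)|)$. Alternatively, suppose that $d=1$, $\E F=0$ and $|F|\le C(1+|z|^2)$. In both bounds only the variables of $F$ are counted. Then
\[
\limsup_{\vep\to0}\int|\Xi_0(F,\chi_\vep)|\,\dd\nu_\vep\le C_\chi\|F\|_\cH .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Talagrand's inequality, we can couple $\nu_\vep$ and $\mu_W$ on the $O(\vep^{-d})$ sites involved, with total mean square distance $O(\alpha_\vep^2\vep^{-d})$. For Lipschitz $F$, the two values of $\Xi_0$ then differ by $O(1)$ in mean. Under $\mu_W$ the variance of $\Xi_0$ is $O(\vep^d\alpha_\vep^{-2})=O(1)$, as in (\ref{eq:static}). This proves (i).

For (ii), divide the lattice into cubes $\Gamma$ with side $L$ larger than the range of $F$, and put $S_\Gamma=\sum_{x\in\Gamma}\chi_\vep(\vep x)\tau_xF$. Split the cubes into $2^d$ classes, so that the sums in one class depend on disjoint variables. It suffices to treat one class.

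In the odd case, let $\E'$ be the conditional expectation given the positions, and let $N_\Gamma$ be one plus the norm of the positions entering $S_\Gamma$. In the other case, let $\E'=\E$ and $N_\Gamma=1$. Under $\E'$ the $S_\Gamma$ are independent and centered. For small $\lambda>0$, the growth bounds give
\[
\log\E'e^{\pm\lambda S_\Gamma}\le\lambda^2u_\Gamma,\qquad u_\Gamma=\E'S_\Gamma^2+C_{L,F}\,N_\Gamma^2\min(1,\lambda N_\Gamma).
\]
The entropy inequality, applied conditionally on the positions in the odd case, yields
\[
\int\Bigl|\sum_\Gamma S_\Gamma\Bigr|\dd\nu_\vep\le\frac{\alpha_\vep^2\vep^{-d}+\log2}\lambda+\lambda\sum_\Gamma\int u_\Gamma\,\dd\nu_\vep .
\]
Take $\lambda=\alpha_\vep/\eta$ with $\eta>0$ fixed. The $u_\Gamma$ are continuous with quadratic growth, and the mean square distance per cube in the coupling tends to zero. We may thus replace $\nu_\vep$ by $\mu_W$ in the last sum, with an error $o(\vep^{-d})$. The second term of $u_\Gamma$ contributes $o(\vep^{-d})$, and the first contributes at most $C_\chi\vep^{-d}(\|F\|_\cH^2+O(L^{-1}))$.

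Multiply by $\vep^d/\alpha_\vep$, let $\vep\to0$, and then let $L\to\infty$. We get the bound $2\eta+C_\chi\|F\|_\cH^2/\eta$. Optimizing over $\eta$ proves (ii).
\end{proof}

\end{document}
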